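\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3cm]{geometry}

\title{Moments of Class Group $L$-functions over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\pD}{{}^p\!D}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
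\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Jet}{Jet}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\begin{abstract}
The $L$-functions of the class group characters of an imaginary quadratic field form a family whose size is only the square root of its conductor, and asymptotic formulas have been limited to its first two moments. We evaluate all of its moments in the function field setting. For each $k$ and each sufficiently large odd $q$, the $k$-th moment agrees with the prediction of Conrey--Farmer--Keating--Rubinstein--Snaith up to a power-saving error, uniformly in the quadratic field, the shifts, and an arbitrary twist. The geometric input is a vanishing theorem for the stalks of Brill--Noether sheaves on hyperelliptic Jacobians.
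\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Class Group $L$-functions}

Let $q$ be an odd prime power, and let $f\in\F_q[x]$ be squarefree of degree $2g+1\geq 5$. The imaginary quadratic field $\F_q(x,\sqrt f)$ is the function field of a hyperelliptic curve $\pi:C\to\PP^1$ of genus $g$ with a single point $\infty$ at infinity. Its ideal class group is $J(\F_q)$, where $J$ is the Jacobian of $C$. We denote the class number by $h$, and the class of $D-(\deg D)\infty$ by $[D]$. For a character $\chi$ of $J(\F_q)$, put
\[L(z,\chi)=\sum_{D\geq 0}\chi([D])\,(z/\sqrt q)^{\deg D}.\]
This is the completed Hecke $L$-function in the variable $z=q^{1/2-s}$, so the central point is $z=1$. Set $n=g-1$. If $\chi\neq1$, then $L(z,\chi)=\det(1-z\Theta_\chi)$ for a conjugacy class $\Theta_\chi$ in $\USp(2n)$.

Over $\mathbb Q$, the first two moments of the corresponding family were computed by Duke--Friedlander--Iwaniec \cite{DFI}. They have since been revisited by Templier \cite{Tem}, applied to non-vanishing by Blomer \cite{Blo}, and extended to arbitrary base number fields by Yang \cite{Yan}. Fouvry and Iwaniec \cite{FI} found that the low-lying zeros have symplectic symmetry. Over $\F_q(x)$ with $q$ large, Shende--Tsimerman \cite{ST} and Sawin \cite{Sa2} proved a mixing theorem for the class group, which is a counterpart of the twisted second moment. We are not aware of an asymptotic formula for any higher moment, either over $\mathbb Q$ or over a fixed $\F_q(x)$.

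\subsection{The Moment Conjecture}

The recipe of Conrey--Farmer--Keating--Rubinstein--Snaith \cite{CFKRS}, which refines the conjectures of Keating--Snaith \cite{KS}, makes a prediction for every moment. Call an effective divisor on $C$ \emph{diagonal} if it is the sum of a pullback from $\PP^1$ and a multiple of $\infty$. Each $a\in J$ is the class of a unique effective divisor $D_a$ of degree at most $g$ which contains neither $\infty$ nor a fiber of $\pi$. For $a\in J(\F_q)$ and $z=(z_1,\dots,z_k)$, define
\[\cA_a(z)=\prod_{i\leq j}(1-z_iz_j)\sum_{\substack{D_1,\dots,D_k\geq0\\ D_a+D_1+\dots+D_k\text{ diagonal}}}\ \prod_{j=1}^k(z_j/\sqrt q)^{\deg D_j}.\]
This is an explicit Euler product, holomorphic for $|z_j|<q^{1/4}$ (see \S\ref{subsec:euler}). For a symmetric function $F$, we write
\[\cS[F](z)=\sum_{\epsilon\in\{\pm1\}^k}\ \prod_{j=1}^k z_j^{n(1-\epsilon_j)}\cdot\frac{F(z_1^{\epsilon_1},\dots,z_k^{\epsilon_k})}{\prod_{i\leq j}(1-z_i^{\epsilon_i}z_j^{\epsilon_j})}.\]
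The poles of the individual terms cancel. The recipe predicts that $\cS[\cA_a]$ is the $k$-th moment twisted by $a$. Our main result confirms this once $q$ is large in terms of $k$.

\begin{theorem}\label{thm:main}
For every $k\geq1$, there is a constant $q_0(k)$ with the following property. For every odd $q\geq q_0(k)$, every $f$ as above, every $a\in J(\F_q)$, and all $z_1,\dots,z_k$ on the unit circle,
\[\Bigl|\frac1h\sum_{\chi\neq1}\chi(a)\prod_{j=1}^kL(z_j,\chi)-\cS[\cA_a](z)\Bigr|\leq q^{\frac12-\frac{g}{2560k^3}}.\]
\end{theorem}

There is no average over $f$ and no restriction on the twist. At the central point we obtain the Keating--Snaith asymptotic.

\begin{corollary}\label{cor:ks}
For fixed $k$ and fixed odd $q\geq q_0(k)$, uniformly in $f$,
\[\frac1h\sum_{\chi\neq1}L(1,\chi)^k=\cA_0(1,\dots,1)\prod_{j=1}^k\frac{j!}{(2j)!}\cdot(2g)^{k(k+1)/2}\Bigl(1+O\Bigl(\frac{\log g}{g}\Bigr)\Bigr).\]
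\end{corollary}

Following Sawin \cite{Sa1}, we expand the product of $L$-functions into irreducible characters of the monodromy group and show that the large representations contribute little. In our setting, the representation of $\Sp(2n)$ with highest weight $\lambda$ corresponds to a perverse sheaf $P_\lambda$ on $J$. These are versions of the Brill--Noether sheaves of Weissauer \cite{Wei}, and are defined in \S\ref{subsec:conv}. The following theorem about them holds for every odd $q$.

\begin{theorem}\label{thm:van}
Let $\lambda$ be a partition with at most $n$ rows and at most $k$ columns, and let $d\geq0$. If $|\lambda|\geq640k^3(d+1)$, then $\cH^{-d}(P_\lambda)=0$.
\end{theorem}

For the family of quadratic characters, the analogous input is the homological stability theorem for braid groups of Miller--Patzt--Petersen--Randal-Williams \cite{MPPR}, which Bergstr\"om--Diaconu--Petersen--Westerland \cite{BDPW} used to compute all moments for large $q$. Three new difficulties arise for class group characters.
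\begin{enumerate}
\item The family is not a configuration space, and it has no stabilization maps. We microlocalize $P_\lambda$ at a point. This expresses the stalk as the cohomology of a sheaf on the space of regular differentials on $C$, which is a space of binary forms of degree $n$.
\item In positive characteristic, the behavior of this sheaf near a multiple root of the form may depend on the positions of the other roots. We show that the dependence factors through a small commutative group, and control it by convolution on that group.
\item The vanishing results from cancellation between different strata. We organize the cancellation in a complex indexed by pairs of roots. Its exactness is proved by Garland's method \cite{Gar}, with the Casimir operator supplying the positivity.
\end{enumerate}

\begin{remark}
The relation between the weights of $\Sp(2n)$ and the zeros of a differential is due to Kr\"amer \cite{Kra}, at the level of characteristic cycles over $\mathbb C$. Proposition \ref{prop:functor} may be viewed as a sheaf-theoretic refinement of it. We have not optimized any constants. In particular, we do not obtain the square-root error term that the recipe suggests, and we prove nothing about moments for $q<q_0(k)$.
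\end{remark}

\section{Hyperelliptic Jacobians}

\subsection{Notation}

Fix $k\geq1$. The letter $A$ denotes a constant depending only on $k$, whose value may change from line to line. Let $\F$ be an algebraic closure of $\F_q$. Choose a prime $\ell\nmid q$, and identify $\Lambda=\overline{\mathbb Q}_\ell$ with $\mathbb C$.

Let $V$ be a symplectic $\Lambda$-vector space of dimension $2n$, and let $\cP_k$ be the set of partitions with at most $n$ rows and at most $k$ columns. For $\lambda\in\cP_k$, we write $V_\lambda$ for the irreducible representation of $\Sp(V)$ and $\spc_\lambda$ for its character. It is a summand of $\bigotimes_{j=1}^k\bigwedge^{\lambda'_j}V$, where $\lambda'$ is the transposed partition.

\subsection{Geometry}

Varieties are over $\F$ unless stated otherwise. We embed $C$ in $J$ by $y\mapsto[y]$, so that the hyperelliptic involution $y\mapsto\bar y$ becomes negation. For $N\leq2g$, the space $H^0(C,\cO(N\infty))$ consists of polynomials in $x$. Therefore,
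\begin{equation}\label{eq:diag}
\text{an effective divisor $D$ of degree at most $2g$ has $[D]=0$ if and only if it is diagonal.}
\end{equation}

Let $\Omega=H^0(C,K_C)=T_0^*J$, and let $\Omega^\times=\Omega\setminus\{0\}$. We identify $\Omega$ with $H^0(\PP^1,\cO(n))$. Thus $\dv\omega=\pi^*E_\omega$ for a divisor $E_\omega$ of degree $n$, whose points we call the \emph{roots} of $\omega$. The scheme-theoretic fibers of the Abel--Jacobi map $C^{(N)}\to J$ are complete linear systems. The pullback of $\omega$ along this map vanishes at $D$ precisely when $\omega\in H^0(C,K_C(-D))$.

\begin{lemma}\label{lem:betti}
If $d_1,\dots,d_k\leq g$, then every fiber of $\prod_jC^{(d_j)}\to J$ has total Betti number at most $A^g$.
\end{lemma}
\begin{proof}
A nonzero ideal of $\F[x,\sqrt f]$ has a unique $\F[x]$-basis $(u,v+w\sqrt f)$ with $u,w$ monic and $\deg v<\deg u$. To a point $(D_j)$ of the fiber over $-a$, attach the ideals $\mathfrak a_j$ of the $D_j$, the ideal $\mathfrak b_0$ of $D_a$, and the products $\mathfrak b_j=\mathfrak b_{j-1}\mathfrak a_j$. Stratify the fiber by the degrees of all the polynomials $u$ and $w$. There are $O_k(g^{4k})$ strata. On each one, the coefficients of the bases are regular functions. So are the coefficients of the generator of $\mathfrak b_k$, normalized to have leading coefficient $1$ at $\infty$.

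Conversely, data with the prescribed degrees and pole order come from a point of the stratum exactly when three conditions hold: the modules are stable under $\sqrt f$; the products of the basis vectors of $\mathfrak b_{j-1}$ and $\mathfrak a_j$ lie in $\mathfrak b_j$; and the proposed generator lies in $\mathfrak b_k$. Each membership is witnessed by a unique pair of polynomials of degree $O_k(g)$, found by dividing by monic polynomials. After adjoining their coefficients as variables, the stratum becomes a closed subvariety of $\A^m$, with $m=O_k(g)$, defined by equations of degree at most $2$. Wan and Zhang \cite[\S1.1]{WZ} bound the total compactly supported Betti number of a closed subvariety of $\A^m$ defined in degree at most $e$ by $3(24e+12)^m$. Summing over the strata proves the lemma.
\end{proof}

\subsection{Constructible Sheaves}

We write $D(X)$ for $D^b_c(X,\Lambda)$. All functors are derived, and Tate twists are omitted over $\F$.

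A complex $F$ on a smooth equidimensional variety $Y$ will be called \emph{semiperverse} if $\cH^j(F)$ is supported in codimension at least $j$ for all $j$. Equivalently, $F\in\pD^{\leq\dim Y}$. This condition is preserved by extensions, exterior products, and smooth pullback, and it can be checked on a smooth cover. Suppose that $F$ is semiperverse, that $Z\subseteq Y$ is locally closed, and that the intersection of $Z$ with the support of $F$ has codimension at least $c$ in $Y$. The hypercohomology spectral sequence gives
\begin{equation}\label{eq:dim}
H^j_c(Z,F)=0\qquad\text{for }j>2\dim Y-c.
\end{equation}

\begin{lemma}[{\cite[4.2.4--4.2.6]{BBD}}]\label{lem:bbd}
Let $p$ be a smooth surjection with connected fibers of dimension $r$. Then $p^*[r]$ is fully faithful on perverse sheaves, and its image is closed under subquotients. If $F$ is perverse, then $p_!F\in\pD^{\leq r}$, and the natural map $F\to p^*\pH^r(p_!F)[r]$ is surjective.
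\end{lemma}

\subsection{Convolution}\label{subsec:conv}

In this subsection, we work over $\F_q$. Pushforward along addition defines a symmetric monoidal product $*$ on $D(J)$. Write $\delta_a$ for the skyscraper sheaf at $a$, and put $\delta=\Lambda_C[1](1/2)$. Because of the shift, $\bigwedge^d\delta$ is the pushforward of $\Lambda[d](d/2)$ from $C^{(d)}$.

The fiber of $C^2\to J$ over $0$ is the antidiagonal. Restricting to it and applying the trace map gives an alternating pairing $\ev:\delta*\delta\to\delta_0$. Let $\coev$ be its Verdier dual, with the appropriate sign. These maps make $\delta$ a self-dual object of dimension $2g-2=2n$. Indeed, $\End(\delta)=\End(\delta_0)=\Lambda$, so the required identities can be checked after applying $R\Gamma$, where they express Poincar\'e duality on $C$.

Let $\Br$ be the Brauer category, that is, the linear symmetric monoidal category freely generated by an object of dimension $2n$ with a nondegenerate alternating pairing. We have constructed a functor $\Br\to D(J)$. In particular, the Brauer algebra $\Br_N$ acts on $\delta^{*N}$. It also surjects onto $\End_{\Sp(V)}(V^{\otimes N})$.

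Let $\lambda\in\cP_k$ and $N=|\lambda|$, and let $\varepsilon\in\Br_N$ be the product of the column antisymmetrizers of $\lambda$. Idempotents lift along surjections of finite-dimensional algebras, so we may choose an idempotent $e_\lambda\in\varepsilon\Br_N\varepsilon$ with $e_\lambda V^{\otimes N}\cong V_\lambda$. Define
\[K_\lambda=e_\lambda\,\delta^{*N}\qquad\text{and}\qquad P_\lambda=\pH^0(K_\lambda).\]
Both are pure of weight $0$. By the decomposition theorem, $P_\lambda$ is geometrically a summand of $K_\lambda$, and hence of the pushforward of $\Lambda[N]$ from $\prod_jC^{(\lambda'_j)}$.

\begin{lemma}\label{lem:trace}
Let $\chi\neq1$, and let $\cL_\chi$ be the corresponding rank one local system on $J$. The trace of Frobenius on $R\Gamma(J_\F,P_\lambda\otimes\cL_\chi)$ is $\spc_\lambda(\Theta_\chi)$.
\end{lemma}
\begin{proof}
The functor $R\Gamma(J_\F,-\otimes\cL_\chi)$ is symmetric monoidal. It sends $\delta$ to the symplectic space $H^1(C_\F,\cL_\chi)(1/2)$, placed in degree $0$, on which the semisimple part of Frobenius is $\Theta_\chi$. It therefore sends $K_\lambda$ to $V_\lambda$, in degree $0$. By the decomposition theorem, it sends $\pH^i(K_\lambda)$ to a complex concentrated in degree $-i$. The hard Lefschetz theorem forces this complex to vanish when $i\neq0$.
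\end{proof}

\section{Microlocalization}

The microlocalization of a sheaf at a point is the Fourier transform of its specialization to the tangent space. For \'etale sheaves, specialization was constructed by Verdier \cite{Ver}; see \cite{SXY} for a recent account of the resulting microlocalization. We apply it to the convolution powers of $\delta$. The outcome is that each way of separating the zeros of a differential produces a functor on the representations of a subgroup of $\Sp(V)$.

\subsection{Definition and First Properties}

Let $\cD\to J\times\A^1$ be the deformation to the normal cone of $0\in J$. For a variety $X$ over $J$, write $X_0$ for the scheme-theoretic fiber over $0$, and put $\cD_X=X\times_J\cD$. The family $\cD_X\to\A^1$ has general fiber $X$ and special fiber $X_0\times\Omega^\vee$. For $F\in D(X)$, let $\nu_X(F)$ be the nearby cycles of the pullback of $F$. Fix an Artin--Schreier sheaf $\cL_\psi$, and define
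\[\mu_X(F)=\operatorname{pr}_!\bigl(\nu_X(F)\otimes\cL_\psi(\langle\omega,v\rangle)\bigr)\in D(X_0\times\Omega),\]
where $\operatorname{pr}$ forgets $v\in\Omega^\vee$. We abbreviate $\mu=\mu_J$. With this normalization, $\mu(\delta_0)=\Lambda_\Omega$.

\begin{lemma}\label{lem:mu}\quad
\begin{enumerate}
\item The functor $\mu_X[g]$ is perverse $t$-exact. It commutes with proper pushforward, and with Verdier duality up to the involution $\omega\mapsto-\omega$.
\item For $F\in D(J)$, we have $R\Gamma_c(\Omega,\mu F)\cong F_0[-2g]$.
\item If the normal cone of $X_0$ in $X$ lies in a subbundle $\mathcal N\subseteq X_0\times\Omega^\vee$, then $\mu_X(F)$ is pulled back from $\mathcal N^\vee$.
\item If $X$ is smooth, then $\mu_X(\Lambda)$ is supported on the points $(x,\omega)$ such that the pullback of $\omega$ to $X$ vanishes at $x$.
\item Regard $X\times X'$ as a variety over $J$ by addition. There is a natural map
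\[\mu_X(F)\otimes\mu_{X'}(F')\to\mu_{X\times X'}(F\boxtimes F'),\]
whose source is extended by zero from $X_0\times X'_0\times\Omega$. It is compatible with proper pushforward. It is an isomorphism over any open subset of $X\times X'$ on which the subschemes $X_0\times X_0'$ and $(X\times X')_0$ agree.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (1) combines the corresponding properties of nearby cycles \cite[\S4]{Ill} and of the Fourier transform \cite[\S1]{Lau}. Statement (2) follows from Fourier inversion and Verdier's isomorphism $\nu_J(F)_0\cong F_0$ \cite[\S8]{Ver}. For (3), note that $\nu_X(F)$ is supported on the normal cone.

For (4), suppose that the pullback of $\omega$ is nonzero at $x$. Choose coordinates on $J$ at $0$, the first of which has differential $\omega$, and let $s_1,\dots,s_g$ be their pullbacks to $X$. Then $\cD_X$ is locally given by the equations $s_i=tv_i$. \'Etale locally, we may write $X=X'\times\A^1$ with last coordinate $s_1$. For $i\geq2$, we then have $s_i=s_i'+r_is_1$, where $s_i'$ is a function on $X'$. In the coordinates $v_1$ and $v_i'=v_i-r_iv_1$, the space $\cD_X$ is the product of $\{s'_i=tv_i'\}$ with the $v_1$-line. Thus $\nu_X(\Lambda)|_{\{x\}\times\Omega^\vee}$ is pulled back from the quotient by a line on which $\omega\neq0$, and its Fourier transform vanishes at $\omega$.

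For (5), addition induces a map $m:\cD_X\times_{\A^1}\cD_{X'}\to\cD_{X\times X'}$ which is the identity on general fibers. Nearby cycles $\Psi$ commute with exterior products \cite[\S4]{Ill}, and the Fourier transform takes additive convolution to tensor product. The desired map is therefore induced by the base change morphism $m_!\Psi\to\Psi m_!$. The closures of the general fibers in the source and target of $m$ are the deformations to the normal cones of $X_0\times X_0'$ and $(X\times X')_0$. Where these subschemes agree, $m$ identifies the closures, and the base change morphism is an isomorphism.
\end{proof}

\subsection{Splittings}

Let $Y\to\Omega^\times$ be \'etale. A \emph{splitting} over $Y$ is a partition of the relative divisor $\dv\omega\subset C\times Y$ into open and closed \emph{parts} $S$, each of constant degree, which are permuted by the hyperelliptic involution. Given a splitting, choose a decomposition $V=\bigoplus_SV_S$ with $\dim V_S=\deg S$, in which $V_S$ pairs only with $V_{\bar S}$. Let $H\subseteq\Sp(V)$ be its stabilizer. It has a factor $\Sp(V_S)$ for each part with $S=\bar S$, and a factor $\GL(V_S)$ for each set $\{S,\bar S\}$ with $S\neq\bar S$.

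\begin{proposition}\label{prop:functor}
For each $a\in J$, there is a linear functor $\cF_a:\Rep(H)\to D(Y)$, compatible with \'etale pullback and with refinement of the splitting, which has the following properties.
\begin{enumerate}
\item The complex $\cF_a(M)[g]$ is perverse for all $M$, and $\cF_0(\Lambda)=\Lambda_Y$.
\item Regard $C^N$ as a variety over $J$ by $(y_j)\mapsto a+\sum[y_j]$. Then $\cF_a(V_{S_1}\otimes\dots\otimes V_{S_N})$ is the pushforward to $Y$ of the restriction of $\mu_{C^N}(\Lambda[N])$ to $S_1\times_Y\dots\times_YS_N$. In particular, it is supported where $a+\sum[y_j]=0$ has a solution with $y_j\in S_j$.
\item We have $\cF_a(V_\lambda)\cong\mu(P_\lambda*\delta_a)|_Y$.
\item There are natural maps $\cF_0(M)\otimes\cF_a(M')\to\cF_a(M\otimes M')$, equal to the identity when $M=\Lambda$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\cF^N=\mu(\delta^{*N}*\delta_a)|_Y$. These complexes define a linear functor on $\Br$. By Lemma \ref{lem:mu}, $\cF^N$ is the pushforward of a complex supported on the locus where every $y_j$ lies in $\dv\omega$. This locus is finite over $Y$, so $\cF^N[g]$ is perverse. The open and closed conditions $y_j\in S$ define commuting idempotents $e_S^{(j)}$ of $\cF^N$, with $\sum_Se_S^{(j)}=1$. They satisfy four relations.
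\begin{itemize}
\item They are permuted in the evident way by the symmetric group.
\item They commute with $\ev$ and $\coev$ applied to other factors. Indeed, these maps are pushed forward from maps of complexes on the product of $Y$ with the remaining copies of $C$.
\item If $S'\neq\bar S$, then $\ev\circ e_S^{(1)}e_{S'}^{(2)}=0$ and $e_S^{(1)}e_{S'}^{(2)}\circ\coev=0$. Indeed, both $\ev$ and $\coev$ factor through a complex supported on the antidiagonal.
\item If $r=\deg S+1$, then the antisymmetrizer on the first $r$ factors kills $e_S^{(1)}\cdots e_S^{(r)}\cF^N$. Indeed, by Lemma \ref{lem:mu}(4) for $C^{(r)}\times C^{N-r}$, its image is supported on divisors $D\leq S$ of degree $r$, and there are none.
\end{itemize}

Let $\Br'$ be the symmetric monoidal category obtained from $\Br$ by freely adjoining a complete set of orthogonal idempotents $e_S$ of the generating object, with $e_{\bar S}$ adjoint to $e_S$. Its morphisms are linear combinations of Brauer diagrams whose strands are colored by the parts. The first three relations allow the idempotents to slide along strands, so they extend our functor to $\Br'$. By the fourth, the extension kills the tensor ideal generated by the antisymmetrizers on $\deg S+1$ strands of color $S$.

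Let $t_S$ be the trace of $e_S$. Taking traces of the antisymmetrizers shows that $\binom{t_S}{\deg S+1}$ lies in this ideal. Modulo the ideal, the commuting elements $t_S$ are therefore semisimple with eigenvalues in $\{0,\dots,\deg S\}$. Since $\sum t_S=2n=\sum\deg S$, it follows that $t_S=\deg S$. By the first and second fundamental theorems of invariant theory for general linear and symplectic groups \cite{GW}, the quotient of $\Br'$ by the ideal is the full subcategory of $\Rep(H)$ on the tensor powers of $V$. Passing to direct sums and summands defines $\cF_a$.

Properties (1) and (2) and the stated compatibilities hold by construction. We have $\cF_a(V_\lambda)=\mu(K_\lambda*\delta_a)|_Y$, so (3) follows from (1) and the $t$-exactness of $\mu[g]$. Finally, the map of Lemma \ref{lem:mu}(5) is natural for morphisms in $D(J)$. It also commutes with the idempotents, since it is pushed forward from $C^N\times C^{N'}\times Y$. This gives (4).
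\end{proof}

Since morphisms are described by colored diagrams, the choice of decomposition of $V$ plays no role.

\subsection{Factorization}

A \emph{block} of a splitting is a divisor $B\leq E_\omega$ such that $\pi^*B=S\cup\bar S$ for a part $S$. If $B$ is a sum of distinct blocks, let $V_B$ be the sum of the $V_S$ with $S\leq\pi^*B$. A representation of $H$ has \emph{level $k$ on $B$} if all of its irreducible constituents occur in $(\bigwedge^\bullet V_B)^{\otimes k}$. These constituents then occur in tensor powers $V_B^{\otimes N}$ with $N\leq2k\deg B$.

\begin{lemma}\label{lem:kunneth}
Let $B$ and $B'$ be disjoint sums of blocks, with $B$ disjoint from $\pi(D_a)$ and $2k\deg(B+B')\leq g$. If $M$ and $M'$ have level $k$ on $B$ and $B'$ respectively, then
\[\cF_0(M)\otimes\cF_a(M')\xrightarrow{\ \sim\ }\cF_a(M\otimes M').\]
\end{lemma}
\begin{proof}
By naturality, we may take $M=V_B^{\otimes N}$ and $M'=V_{B'}^{\otimes N'}$ with $N+N'\leq g$. Put $N''=N'+\deg D_a$, so that $N+N''\leq2g$. The addition map $C^{(N)}\times C^{(N'')}\to C^{(N+N'')}$ is \'etale on the open set of divisors $(D,D')$ with disjoint images in $\PP^1$. There, $D+D'$ is diagonal if and only if both $D$ and $D'$ are. By (\ref{eq:diag}), the preimage of $(C^{(N+N'')})_0$ and the product $(C^{(N)})_0\times(C^{(N'')})_0$ have the same points on this open set. Both are smooth, so they agree there as schemes. Pull this equality back to $C^N\times C^{N'}$, adding $D_a$ to the second divisor, and apply Lemma \ref{lem:mu}(5).
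\end{proof}

We need two kinds of parameter spaces $\cB$ for a block $B$ of degree $b$. In the first, $\cB=(\PP^1)^{(b)}$ and $\pi^*B$ is a single part. In the second, $\cB$ is the set of $S\in C^{(2)}$ disjoint from $\bar S$, and $B=\pi_*S$ has degree $b=2$.

Let $Y_\cB\subset\cB\times\Omega^\times$ be the locus where $B\leq E_\omega$ and $B$ is disjoint from $E_\omega-B$. It is \'etale over $\Omega^\times$, and it carries a splitting with blocks $B$ and $E_\omega-B$. Let $\Jet_\cB$ parametrize a point of $\cB$ together with a generator of $\cO(n)(-B)|_{kB}$. It is smooth of dimension $(k+1)b$. If $(k+1)b\leq g$, then restriction of sections makes $Y_\cB\to\Jet_\cB$ a bundle of affine spaces.

\begin{lemma}\label{lem:jet}
If $2kb\leq g$ and $M$ has level $k$ on $B$, then the complex $\cF_a(M)$ on $Y_\cB$ is pulled back from $\Jet_\cB$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:bbd}, we may assume that $M=\bigotimes_{j=1}^k\bigwedge^{d_j}V_B$. Let $X=\prod_jC^{(d_j)}$, mapped to $J$ through the divisor $D=D_a+\sum D_j$. Let $X_\cB\subseteq X_0\times\cB$ be the reduced locus where every $D_j\leq\pi^*B$; it is finite over $\cB$. Up to a shift, $\cF_a(M)$ is the pushforward of $\mu_X(\Lambda)$ from $X_\cB\times_\cB Y_\cB$.

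The normal cone of $X_0$ lies in the pullback of the normal bundle of the linear system $|D|$. By Lemma \ref{lem:mu}(3), $\mu_X(\Lambda)$ is pulled back from the vector bundle with fibers $\Omega/H^0(C,K_C(-D))$. On $X_\cB$, the divisor $D$ is diagonal by (\ref{eq:diag}). Since $D_a$ contains neither $\infty$ nor a fiber of $\pi$, it follows that $D\leq k\pi^*B$. Hence the map from $X_\cB\times_\cB Y_\cB$ to this vector bundle factors through $X_\cB\times_\cB\Jet_\cB$. We conclude by proper base change.
\end{proof}

\subsection{Double Roots}

Let $\cB$ be a parameter space of the second kind. Let $\iota:\Delta\hookrightarrow Y_\cB$ be the smooth irreducible divisor on which $S$ is nonreduced, and let $\jmath$ be the inclusion of its complement. Let $\cJ_1\in D(C^2)$ be the derived $*$-extension of the constant sheaf from the complement of the diagonal.

\begin{proposition}\label{prop:double}
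Assume that $4k\leq g$. Let $M$ be a nontrivial irreducible representation of $\GL(V_S)$ of level $k$, and consider the triangle
\[R\to\cF_0(M)\to\cE\to,\qquad R=\iota_*\iota^!\cF_0(M),\quad\cE=\jmath_*\jmath^*\cF_0(M).\]
\begin{enumerate}
\item The complex $\cE$ is the pullback from $\cB$ of a summand of the pushforward of $\cJ_1$ along $C^2\to C^{(2)}$.
\item Both $R$ and $\cE$ are pullbacks of semiperverse complexes on $\Jet_\cB$.
\end{enumerate}
\end{proposition}
\begin{proof}
On the double cover of $Y_\cB\setminus\Delta$ where $S=y_1+y_2$, the splitting can be refined, and $\GL(V_S)$ is replaced by its maximal torus $T$. For a character $\gamma$ of $T$, the complex $\cF_0(\gamma)$ is supported where $\gamma_1[y_1]+\gamma_2[y_2]=0$. If $\gamma\neq0$, this is a proper closed subset. If moreover $|\gamma_1|,|\gamma_2|\leq k$, it is empty by (\ref{eq:diag}). So $\cF_0(M)$ becomes the constant sheaf with fiber $M^T$ on the double cover. Since $\dim M^T\leq1$, this proves (1).

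By Lemma \ref{lem:jet} and smooth base change, $R$ and $\cE$ are pulled back from $\Jet_\cB$. The complex $\cE$ is semiperverse and lies in degrees $0$ and $1$. Thus $R$ is supported on $\Delta$, and $\cH^j(R)=\cH^j(\cF_0(M))$ for $j\geq3$. It remains to show that $\cH^2(R)$ vanishes at a geometric generic point $\xi$ of $\Delta$.

For an arbitrary representation $N$ of $\GL(V_S)$, put $\Phi(N)=\cH^0(\cF_0(N))_\xi$. By perversity, $\Phi(N)$ injects into the stalk at the geometric generic point of $Y_\cB$, which is $N^T$. By Proposition \ref{prop:functor}(4), we have $\Phi(N)\otimes\Phi(N')\subseteq\Phi(N\otimes N')$. The irreducible representations with nonzero $T$-invariants are $N_r=\Sym^{2r}V_S\otimes\det^{-r}$ for $r\geq0$. Let $v_r$ span $N_r^T$.

\emph{Step 1.} If $v_r\in\Phi(N_r)$ for some $r\geq1$, then $v_2\in\Phi(N_2)$. To see this, identify $N_r$ with the spherical harmonics of degree $r$, and $v_r$ with the Legendre polynomial $p_r$. Since
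\[\int_{-1}^1p_r^2\,p_2=\frac{2r(r+1)}{(2r-1)(2r+1)(2r+3)}\neq0,\]
there is an equivariant map $N_r\otimes N_r\to N_2$ taking $v_r\otimes v_r$ to $v_2$.

\emph{Step 2.} We have $v_2\notin\Phi(N_2)$. Consider the complex $\cF=\cF_0(V^{\otimes4})$ on $\Omega^\times$. Where $E_\omega$ is reduced, there is \'etale locally a splitting with the parts $\pi^*x$, for $x\in E_\omega$, and $H=\Sp(2)^n$. Let $\theta_x\in V_x\otimes V_x$ be dual to the symplectic form. The $H$-invariant vector $w=\sum_x\theta_x\otimes\theta_x$ is given by a sum of colored diagrams which does not depend on the order of the roots. It thus defines a section of $\cH^0(\cF)$ on the complement of the discriminant. The vector $w$ is not $\Sp(V)$-invariant, since $n\geq2$.

Near $\xi$, there is a splitting with $H=\GL(V_S)\times\Sp(2)^{n-2}$. The vector $w$ is fixed by $\Sp(2)^{n-2}$ and by the normalizer of $T$. Only $N_0$, $N_1$, and $N_2$ occur among the $N_r$ in $V^{\otimes4}$, and the normalizer acts on $v_1$ by a nontrivial character. So $w$ lies in a sum of copies of $N_0^T$ and $N_2^T$.

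Suppose that $v_2\in\Phi(N_2)$. Then $w$ extends across the generic point of the discriminant, and hence to an open set $U\subseteq\Omega^\times$ whose complement has codimension at least $2$. Together with the three $\Sp(V)$-invariants in $V^{\otimes4}$, this gives $\dim H^0(U,\cF)\geq4$. On the other hand, $\cF$ is the restriction of $\mu P$, where $P=\pH^0(\delta^{*4})$. By Lemma \ref{lem:mu} and (\ref{eq:dim}),
\[H^0(U,\cF)^\vee\cong H^{2g}_c(-U,\cF)\cong H^{2g}_c(\Omega,\mu P)\cong\cH^0(P)_0.\]
The last space is a summand of $H^4((C^4)_0,\Lambda)$. By (\ref{eq:diag}), $(C^4)_0$ is a surface with three irreducible components, so this is a contradiction.

\emph{Step 3.} The first two steps show that $\dim\Phi(N)$ is the multiplicity of the trivial representation in $N$. Choose $N=V_S^{\otimes r}\otimes V_{\bar S}^{\otimes r'}$ containing $M$. By Lemma \ref{lem:mu}(1) and Proposition \ref{prop:functor}(2), $\cF_0(N)[g]$ is self-dual up to $\omega\mapsto-\omega$, an involution which preserves $\Delta$. Hence $\cH^2(\iota^!\cF_0(N))_\xi$ has the same dimension as $\Phi(N)$. Each trivial summand of $N$ contributes one dimension to this space, so $M$ contributes nothing.
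\end{proof}

\section{Stalks of Brill--Noether Sheaves}

This section contains the proof of Theorem \ref{thm:van}. We fix $\lambda\in\cP_k$, an integer $d\geq0$, and a point $a\in J$. A complex is \emph{negligible} if its compactly supported cohomology vanishes in all degrees $\geq2g-d$. Negligibility passes to extensions, summands, and shifts $[t]$ with $t\geq0$. A complex is negligible if its restrictions to the strata of a stratification are.

\subsection{Marked Pairs}

A point of $\PP^1$ is \emph{special} if it is a branch point or lies in $\pi(D_a)$. A root of $\omega$ is \emph{good} if it is simple and not special. Let $b(\omega)$ be $n$ minus the number of good roots. A root of multiplicity $e$ which is not good imposes at least $e/2$ conditions. Thus the closed locus $b(\omega)>2d$ has codimension greater than $d$.

A \emph{pair} for $\omega$ is an effective divisor $S\leq\dv\omega$ of degree $2$ which is disjoint from $\bar S$ and from $\dv\omega-S$, and which has no point over a special point. We allow $S$ to be nonreduced. Two pairs are \emph{independent} if their images in $\PP^1$ are disjoint.

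Let $Y_i$ parametrize $\omega\in\Omega^\times$ together with pairwise independent pairs $S_1,\dots,S_i$. It is \'etale over $\Omega^\times$. It is also affine over $\Omega^\times$, being the complement of a locally principal closed subscheme in a finite $\Omega^\times$-scheme.

For a pair $S$, let $\rho_S\in\End(V_\lambda)$ be the projection onto the sum of the nontrivial $\GL(V_S)$-isotypic components. The projections of independent pairs commute. Using the tautological splitting over $Y_i$, we define
\[Q_i=\cF_a(\rho_{S_1}\cdots\rho_{S_i}V_\lambda)\in D(Y_i).\]
In particular, $Q_0=\mu(P_\lambda*\delta_a)|_{\Omega^\times}$. We will show that $Q_i$ is negligible for suitably large $i$, and then descend to $i=0$.

\subsection{Vanishing with Many Pairs}

Let $C^\circ\subset C$ be a nonempty open subset which is stable under the involution and contains no Weierstrass point. Fix $s$ disjoint two-element subsets of $\{1,\dots,r\}$, which we call \emph{couples}. Let $\cJ$ be the complex on $(C^\circ)^r$ obtained by tensoring one copy of $\cJ_1$ for each couple. Let $X^\circ\subseteq(C^\circ)^r$ be the complement of the divisors $y_l=\bar y_{l'}$ for all $l\neq l'$, and of the divisors $y_l=y_{l'}$ for which $\{l,l'\}$ is not a couple.

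\begin{lemma}\label{lem:conv}
Let $G$ be a commutative algebraic group and $u:C^\circ\to G$ a morphism, extended multiplicatively to $(C^\circ)^r$. If $F\in\pD^{\leq e}(G)$, then
\[H^j_c(X^\circ,\cJ\otimes u^*F)=0\qquad\text{for }j>e+2r-s/4.\]
\end{lemma}
\begin{proof}
For a variety $X$ with a map $u:X\to G$ and a complex $K$ on $X$, define an endofunctor of $D(G)$ by $\tau_K(F)=p_!(K\otimes\alpha^*F)$. Here $p,\alpha:X\times G\to G$ are given by $p(y,\gamma)=\gamma$ and $\alpha(y,\gamma)=u(y)\gamma$. The stalk of $\tau_K(F)$ at the identity is $R\Gamma_c(X,K\otimes u^*F)$, and $\tau_{K\boxtimes K'}=\tau_K\tau_{K'}$. If $K$ is a constant sheaf, then $\tau_K$ raises the top perverse degree by at most $2\dim X$.

We claim that for $X=(C^\circ)^2$ and $K=\cJ_1$, it raises the top perverse degree by at most $3$. Let $F$ be perverse, and let $\iota$ be the inclusion of the product of the diagonal with $G$. The complex $N=\cJ_1[2]\otimes\alpha^*F$ is carried to $\cJ_1[2]\boxtimes F$ by an automorphism of $X\times G$ over $X$. It is therefore perverse, and $\iota^!N=0$. By Lemma \ref{lem:bbd}, it surjects onto $p^*F'[2]$, where $F'=\pH^4(\tau_K(F))$. The functor $\pH^1\iota^!$ is right exact on perverse sheaves, so it kills $p^*F'[2]$. By purity, this forces $F'=0$, as claimed.

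Call a nonempty intersection of the removed divisors a \emph{flat}, including $(C^\circ)^r$ itself. By induction on dimension and excision, the extension by zero of $\Lambda_{X^\circ}$ is an iterated extension of complexes $\Lambda_L[-t]$, where $L$ is a flat and $0\leq t\leq\codim L$. Fix such a term. Say that a couple is \emph{touched} if one of its indices occurs in an equation for $L$, and let $s'$ be the number of touched couples.

Each untouched couple splits off a factor $((C^\circ)^2,\cJ_1)$. The tensor product of the copies of $\cJ_1$ for the touched couples is an iterated extension of complexes $\Lambda_{\Delta_I}[-|I|]$. Here $I$ is a set of touched couples, and $\Delta_I$ is the intersection of their diagonals. Suppose that $L\cap\Delta_I$ is nonempty, of codimension $c$. Since $t\leq c$, the corresponding functor raises the top perverse degree by at most
\[t+|I|+2(r-c)-(s-s')\leq2r-(c-|I|)-(s-s').\]

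The equations of $L\cap\Delta_I$ partition the indices into classes. A class with $v\geq2$ elements contributes $v-1$ to $c$ and at most $\lfloor v/2\rfloor$ to $|I|$. No class is equal to a couple in $I$: such a couple could only be touched by the equation $y_l=\bar y_{l'}$, which is incompatible with $y_l=y_{l'}$ on $C^\circ$. Hence every class with $v\geq2$ contributes at least $v/4$ to $c-|I|$. Every touched couple meets such a class, so $c-|I|\geq s'/4$. The displayed quantity is therefore at most $2r-s/4$. Taking the stalk at the identity finishes the proof.
\end{proof}

\begin{proposition}\label{prop:many}
If $i>(16k+21)d$ and $8k(i+d)\leq g$, then $Q_i$ is negligible.
\end{proposition}
\begin{proof}
Stratify $Y_i$ by the degree $b$ of the part of $E_\omega-\sum\pi_*S_l$ which does not consist of good roots. By (\ref{eq:dim}), we need only treat the strata with $b\leq2d$. Fix such a $b$, and put $m=n-2i-b$.

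Let $\widetilde Y\to Y_i$ be the \'etale map parametrizing decompositions into disjoint divisors
\[E_\omega=\sum_{l=1}^i\pi_*S_l+B+\sum_{j=1}^m\pi(y_j),\]
where $\deg B=b$ and the $y_j\in C$ lie over non-special points. The preimage $Z\subseteq\widetilde Y$ of our stratum is defined by a condition on $B$ alone, and it is a finite \'etale cover of the stratum. It suffices to show that $Q_i|_Z$ is negligible.

Over $\widetilde Y$, we have a splitting with $H=\Sp(V_B)\times\prod_l\GL(V_{S_l})\times\G_m^m$. The pullback of $Q_i$ is a direct sum of complexes $\cF_a(M_0\otimes M_1\otimes\dots\otimes M_i\otimes\gamma)$. Here the $M_l$ are irreducible of level $k$ on their blocks, $M_l$ is nontrivial for $l\geq1$, and $\gamma\in\mathbb Z^m$ satisfies $|\gamma_j|\leq k$. Put $B'=B+\sum\pi_*S_l$, and note that $4k\deg B'\leq g$.

\emph{Step 1.} The summands with $\gamma\neq0$ are negligible. At a point of the support, there is an effective divisor $D'$ over $B'$, of degree at most $g/2$, such that
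\[a+[D']+\sum\gamma_j[y_j]=0.\]
Represent $\sum\gamma_j[y_j]$ by an effective divisor, using $\bar y_j$ when $\gamma_j<0$. Its sum with $D_a+D'$ is not diagonal, so (\ref{eq:diag}) gives $\sum|\gamma_j|>g/2$. Thus $\gamma$ has at least $d+1$ nonzero entries.

Choose $d+1$ of them, and fix $B$, the $S_l$, and the other points $y_j$. There are finitely many choices of $D'$. For each choice, the difference of two solutions is represented by an effective divisor of degree at most $2k(d+1)\leq 2g$. By (\ref{eq:diag}), the two solutions have the same image in $\PP^1$ as sets. So there are finitely many solutions, the support has codimension at least $d+1$, and (\ref{eq:dim}) applies.

\emph{Step 2.} Now let $\gamma=0$. By Lemma \ref{lem:kunneth}, the summand is $\cF_a(M_0)\otimes\bigotimes_l\cF_0(M_l)$. By Proposition \ref{prop:double}, it is an iterated extension of the complexes
\[K_I=\cF_a(M_0)\otimes\bigotimes_{l\in I}R_l\otimes\bigotimes_{l\notin I}\cE_l,\qquad I\subseteq\{1,\dots,i\}.\]
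Each factor is the pullback of a semiperverse complex on the jet space of its block. The map from $\widetilde Y$ to the product of these jet spaces is smooth. Indeed, $H^0(\PP^1,\cO(n)(-B'))$ surjects onto the sections over $kB'$, since $(k+1)\deg B'\leq g$. Hence $K_I$ is semiperverse. It is supported in codimension at least $|I|$, so $K_I|_Z$ is negligible when $|I|>d$.

\emph{Step 3.} Suppose that $|I|\leq d$. Put $B^+=B+\sum_{l\in I}\pi_*S_l$ and $b^+=\deg B^+\leq4d$. Consider the map on $Z$ which records $B$ and the $S_l$ with $l\in I$. Its target has dimension $b^+$. We examine one nonempty fiber.

Choose a coordinate $x$ on $\PP^1$ whose pole is a branch point outside $B^+$, and let $p^+(x)$ be the monic polynomial defining $B^+$. After ordering the points of the pairs $S_l$ with $l\notin I$, we can write
\[\omega=c\,p^+(x)\prod_{j=1}^r(x-x(y_j)),\qquad c\in\G_m,\quad r=n-b^+.\]
The resulting finite cover of the fiber is $\G_m\times X^\circ$. Here there are $s=i-|I|$ couples, and $C^\circ$ is the complement of the preimage of $B^+$ and the special points.

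The jets of $\omega$ along $B^+$ are given by the image of $c\prod(x-x(y_j))$ in the group
\[G=\bigl(\F[x]/(p^+)^k\bigr)^\times,\]
which is a fiber of the product of the relevant jet spaces. That product has dimension $(k+1)b^+$. Thus $\cF_a(M_0)\otimes\bigotimes_{l\in I}R_l$ is pulled back from an object of $\pD^{\leq(k+1)b^+}(G)$. By Proposition \ref{prop:double}(1), the product of the remaining factors is a summand of the pushforward of $\cJ$.

Apply Lemma \ref{lem:conv} for each $c$, with $u(y)=x-x(y)$. The Leray spectral sequence shows that $H^j_c(Z,K_I)$ vanishes when $j$ exceeds
\[2b^++2+(k+1)b^++2r-s/4\leq2g+4(k+1)d-(i-d)/4.\]
The right side is less than $2g-d$ by the assumption on $i$.
\end{proof}

\subsection{The Complex of Pairs}

Fix a point $(\omega,S_1,\dots,S_i)$ of $Y_i$. On an \'etale neighborhood, take the splitting whose parts are the connected components of $\dv\omega$ at this point. Every pair for $\omega$ is a union of parts, so every $\rho_S$ commutes with $H$.

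A \emph{matching} is a set $\sigma$ of pairs which are independent of each other and of $S_1,\dots,S_i$. Put
\[W_\sigma=\prod_{S\in\sigma}\rho_S\cdot\rho_{S_1}\cdots\rho_{S_i}V_\lambda\qquad\text{and}\qquad W_t=\bigoplus_{|\sigma|=t}W_\sigma,\]
where each matching is given an orientation. The alternating sums of the inclusions $W_\sigma\subseteq W_{\sigma\setminus\{S\}}$ define a differential $\partial:W_t\to W_{t-1}$. This makes $W_\bullet$ a complex of $H$-modules.

\begin{proposition}\label{prop:garland}
If $b(\omega)\leq2d$ and $|\lambda|>k(k+1)(8i+24d+2)$, then $H_t(W_\bullet)=0$ for $0\leq t\leq d$.
\end{proposition}
\begin{proof}
Choose a symplectic basis of $V$ adapted to the splitting, and give $V_\lambda$ an inner product invariant under the corresponding group $\USp(2n)$. The $\rho_S$ are then orthogonal projections. Normalize the invariant form on $\mathfrak{sp}(V)$ so that the standard weights $\epsilon_1,\dots,\epsilon_n$ are orthonormal. By Chebyshev's sum inequality, the Casimir operator acts on $V_\lambda$ by
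\[\sum_j\lambda_j\bigl(\lambda_j+2(n+1-j)\bigr)\geq n|\lambda|.\]

The Casimir operator is the sum of the Casimir operators of the $n$ long root subalgebras $\mathfrak{sp}(2)$ and of one operator $X_\alpha X_{-\alpha}+X_{-\alpha}X_\alpha$ for each of the positive short roots $\alpha=\epsilon_j\pm\epsilon_{j'}$. The weights of $V_\lambda$ have coordinates of absolute value at most $k$. Hence operators of the first type are at most $k(k+2)$, and those of the second type are at most $2k(k+1)$. If $j$ and $j'$ correspond to good roots of $\omega$, then $\alpha$ is a root of $\GL(V_S)=\GL(V_{\bar S})$ for a pair $S$ over them. In this case, the operator is at most $2k(k+1)\rho_S=k(k+1)(\rho_S+\rho_{\bar S})$.

Let $\sigma$ be a matching of size $t\leq d$. Let $m$ be the number of good roots which lie under none of the $S_l$ and none of the members of $\sigma$. Then $n-m\leq2i+4d$, and at most $2n(n-m)$ positive short roots involve one of the other $n-m$ indices. Summing over the pairs $S$ that can be added to $\sigma$, we obtain
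\begin{equation}\label{eq:casimir}
\sum_S\rho_S\ \geq\ n\Bigl(\frac{|\lambda|}{k(k+1)}-2-4(2i+4d)\Bigr).
\end{equation}

The adjoint $\partial^*$ is the alternating sum of the maps $\rho_S:W_\sigma\to W_{\sigma\cup\{S\}}$. Consider the Laplacian $\partial\partial^*+\partial^*\partial$ on $W_t$. Its diagonal block at $\sigma$ is $t+\sum_S\rho_S$, with the sum as in (\ref{eq:casimir}). An off-diagonal block replaces some $S\in\sigma$ by a pair $S'$. If $S'$ is independent of $S$, then the contributions of $\partial\partial^*$ and $\partial^*\partial$ cancel. Otherwise, the block is $\pm\rho_{S'}$.

At most $8n$ pairs fail to be independent of a given pair. The off-diagonal part therefore has at most $8nt$ nonzero blocks in each row and column, and its norm is at most $8nd$. By (\ref{eq:casimir}), the Laplacian is positive definite.
\end{proof}

\subsection{Descending Induction}

\begin{proof}[Proof of Theorem \ref{thm:van}]
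Assume that $|\lambda|\geq640k^3(d+1)$. Since $|\lambda|\leq kn$, we have $g>640k^2(d+1)$. Put $i_0=(16k+21)d+1$. Proposition \ref{prop:many} applies when $i_0\leq i\leq i_0+d$, because $8k(i+d)\leq312k^2(d+1)$. Proposition \ref{prop:garland} applies when $i<i_0$, because then $8i+24d+2<320k(d+1)$.

We prove that $Q_i$ is negligible for all $i<i_0$ by descending induction. Let $\phi_t:Y_{i+t}\to Y_i$ forget the last $t$ pairs, and let $\cC_t$ be the summand of $\phi_{t!}Q_{i+t}$ on which permutations of these pairs act by the sign character. Since $\phi_t$ is \'etale and affine, $\cC_t[g]$ is perverse. The inclusions of summands and the trace maps for \'etale morphisms give a complex of shifted perverse sheaves
\[\cC_{d+1}\to\dots\to\cC_1\to\cC_0=Q_i.\]
Let $\cT\in D(Y_i)$ be its totalization, formed using the realization functor \cite[\S3.1]{BBD}. It is an iterated extension of the $\cC_t[t]$, so it is semiperverse. By (\ref{eq:dim}), it is negligible on the locus $b(\omega)>2d$.

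At any other point, the stalk of the complex of sheaves $\cH^j(\cC_\bullet)$ is obtained by applying the linear functor $\cH^j(\cF_a(-))_\omega$ to $W_{d+1}\to\dots\to W_0$. The category $\Rep(H)$ is semisimple, so Proposition \ref{prop:garland} shows that this complex is exact except in degree $d+1$. Hence $\cH^j(\cT)$ is a subsheaf of $\cH^{j+d+1}(\cC_{d+1})$ on the locus $b(\omega)\leq2d$. Thus $\cT[-d-1]$ is semiperverse there, and $\cT$ is negligible on all of $Y_i$.

The complex $Q_i$ is an iterated extension of $\cT$ and the $\cC_t[t-1]$ with $1\leq t\leq d+1$. The latter are negligible by the inductive hypothesis and Proposition \ref{prop:many}. This completes the induction.

Taking $i=0$, we find that $\mu(P_\lambda*\delta_a)$ is negligible on $\Omega^\times$. It is also negligible at the origin, which has codimension $g>d$. By Lemma \ref{lem:mu}(2),
\[\cH^{-d}(P_\lambda)_{-a}\cong H^{2g-d}_c(\Omega,\mu(P_\lambda*\delta_a))=0.\]
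The point $a$ was arbitrary, so the theorem follows.
\end{proof}

\section{The Moment Formula}

We return to $\F_q$ and fix $a\in J(\F_q)$. We assume throughout that $q\geq4^8$, and we put $\eta=1/(1280k^3)$. Recall that $h\geq(\sqrt q-1)^{2g}\geq(q/4)^g$.

\subsection{Averages of Irreducible Characters}

\begin{proposition}\label{prop:average}
For every $\lambda\in\cP_k$,
\[\Bigl|\frac1h\sum_{\chi\neq1}\chi(a)\spc_\lambda(\Theta_\chi)\Bigr|\leq A^gq^{1/2-\eta|\lambda|}.\]
\end{proposition}
\begin{proof}
By the trace formula, orthogonality of characters, and Lemma \ref{lem:trace}, the average equals
\[\operatorname{tr}\bigl(\operatorname{Frob},(P_\lambda)_{-a}\bigr)-\tfrac1h\operatorname{tr}\bigl(\operatorname{Frob},R\Gamma(J_\F,P_\lambda)\bigr).\]
The stalk has total dimension at most $A^g$ by Lemma \ref{lem:betti}. Its part in degree $-d$ has weights at most $-d$, and by Theorem \ref{thm:van} it vanishes unless $d>2\eta|\lambda|-1$. This bounds the first term.

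The complex $R\Gamma(J_\F,P_\lambda)$ lies in degrees at most $g$, so it has weights at most $g$ by \cite{Del}. It is a summand of the shifted cohomology of $\prod_jC^{(\lambda'_j)}$, which has dimension at most $A^g$. The second term is therefore at most $A^gq^{-g/2}$. This suffices, since $|\lambda|\leq kg$.
\end{proof}

\subsection{The Diagonal Series}\label{subsec:euler}

The sum defining $\cA_a$ is an Euler product over the places $P$ of $\F_q(x)$. Put $t_j=(z_j/\sqrt q)^{\deg P}$, and let $s_{(m)}$ be the complete symmetric polynomial of degree $m$. If $P$ does not lie under $D_a$, then the local factor is
\[\sum_{m\geq0}s_{(m)}(t)^2,\qquad\prod_j(1-t_j^2)^{-1},\qquad\sum_{m\text{ even}}s_{(m)}(t),\qquad\text{or}\qquad\prod_j(1-t_j)^{-1},\]
according as $P$ is split, inert, finite and ramified, or infinite. In the first two cases, it equals
\[1+\sum_jt_j^2+\Bigl(1+\Bigl(\frac fP\Bigr)\Bigr)\sum_{i<j}t_it_j+O(|t|^4).\]
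Let $N_C(u)$ be the numerator of the zeta function of $C$. Comparing Euler products, we get
\begin{equation}\label{eq:euler}
\cA_a(z)=\prod_{i<j}N_C(z_iz_j/q)\cdot\prod_PA_P(z),
\end{equation}
where $A_P=1+O(|t|^4)$ outside a set of at most $3g+2$ places. Hence $\cA_a$ is holomorphic for $|z_j|<q^{1/4}$. On $|z_j|\leq q^{1/8}$, each exceptional factor is $O_k(1)$, the product of the others is $O_k(1)$, and $|N_C(z_iz_j/q)|\leq4^g$. So $|\cA_a|\leq A^g$ there. By Cauchy's estimates,
\begin{equation}\label{eq:tail}
\text{the terms of $\cA_a$ of degree $>g$ sum to at most $A^gq^{-g/8}$ on $|z_j|\leq2$.}
\end{equation}

\subsection{Completing the Proof}

The dual Cauchy identity for $\Sp(2n)\times\Sp(2k)$ (see \cite{BG}), combined with the Weyl character formula, states that
\[\prod_{i<j}(z_i-z_j)\prod_{i\leq j}(1-z_iz_j)\prod_j\det(1-z_j\Theta)=\sum_{\lambda\in\cP_k}(-1)^{|\lambda|}\spc_\lambda(\Theta)\det\bigl(z_i^{l_j}-z_i^{2n+2k-l_j}\bigr)_{i,j},\]
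where $l_j=\lambda'_j+k-j$. With $s_{\lambda'}$ denoting the Schur polynomial, put
\[F(z,\Theta)=\sum_{\lambda\in\cP_k}(-1)^{|\lambda|}\spc_\lambda(\Theta)s_{\lambda'}(z).\]
Expanding each determinant by rows gives
\begin{equation}\label{eq:cauchy}
\prod_j\det(1-z_j\Theta)=\cS[F(\cdot,\Theta)](z).
\end{equation}
In the same expansion, every monomial involving one of the exponents $2n+2k-l_j$ has degree greater than $\binom k2+g$. Therefore,
\begin{equation}\label{eq:low}
F(z,\Theta)\text{ and }\prod_{i\leq j}(1-z_iz_j)\prod_j\det(1-z_j\Theta)\text{ agree in degrees }\leq g.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F_a(z)=\frac1h\sum_{\chi\neq1}\chi(a)F(z,\Theta_\chi)$. By (\ref{eq:cauchy}), the moment equals $\cS[F_a](z)$. We claim that
\begin{equation}\label{eq:compare}
|F_a(z)-\cA_a(z)|\leq A^gq^{1/2-\eta g}\qquad\text{for }|z_j|\leq2.
\end{equation}

We first consider the terms of degree at most $g$. Averaging $\chi(a)\prod_jL(z_j,\chi)$ over all characters selects the tuples with $[D_a+\sum D_j]=0$. In this range of degrees, these are the diagonal tuples, by (\ref{eq:diag}). The trivial character contributes at most $A^gq^{g/2}/h$ to each coefficient. By (\ref{eq:low}), the terms of $F_a-\cA_a$ of degree at most $g$ thus sum to at most $A^gq^{-g/2}$.

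The remaining terms of $\cA_a$ are bounded by (\ref{eq:tail}). Those of $F_a$ come from partitions with $|\lambda|>g$, and are bounded by Proposition \ref{prop:average}, since $\sum_{\lambda\in\cP_k}|s_{\lambda'}(z)|\leq A^g$. This proves (\ref{eq:compare}).

Let $E$ be any symmetric function holomorphic near the polydisc $|z_j|\leq2$. The product of $(z_1\cdots z_k)^{-n}\cS[E]$ with the Weyl denominator of $\Sp(2k)$ is holomorphic on $1/2\leq|z_j|\leq2$, and is alternating under the Weyl group. It is therefore divisible by the Weyl denominator, and $\cS[E]$ is holomorphic on this region.

Take $E=F_a-\cA_a$, and apply the maximum principle on the product of the annuli $2^{-j/k}\leq|z_j|\leq2^{j/k}$. On the distinguished boundary, the denominators in $\cS[E]$ are bounded below in terms of $k$. Hence (\ref{eq:compare}) gives $|\cS[E](z)|\leq A^gq^{1/2-\eta g}$ when all $|z_j|=1$. The theorem follows as soon as $q\geq A^{2/\eta}$.
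\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ks}]
Write $\alpha=\cA_0(1,\dots,1)$, which is positive by (\ref{eq:euler}). We may assume that $g$ is large. Consider the region $|\log z_j|\leq k/g$. We have $\log N_C(u)=\sum_mc_mu^m/m$ with $|c_m|\leq\min(q^m,2gq^{m/2})$. So $\log N_C(z_iz_j/q)$ and its first derivatives in $z$ are $O(\log g)$ on this region. After enlarging $q_0(k)$, each $A_P$ is within $1/2$ of $1$. For $P\mid f$, we have $A_P=1+O(|t|^2)$, and $\sum_{P\mid f}q^{-\deg P}\deg P=O(\log g)$. The same estimates therefore hold for $\log\prod_PA_P$. It follows that
\[\alpha\geq g^{-O(1)}\qquad\text{and}\qquad\cA_0(z)=\alpha\bigl(1+O(g^{-1}\log g)\bigr).\]
The maximum principle on the polydisc $|\log z_j|\leq j/g$ now gives
\[\cS[\cA_0-\alpha](1,\dots,1)=O\bigl(\alpha\,g^{k(k+1)/2-1}\log g\bigr).\]
Finally, integrating (\ref{eq:cauchy}) shows that $\cS[1](1,\dots,1)$ is the average of $\det(1-\Theta)^k$ over $\USp(2n)$. By \cite{KS}, this average is $\prod_{j=1}^k\frac{j!}{(2j)!}\cdot(2g)^{k(k+1)/2}(1+O(1/g))$. The error in Theorem \ref{thm:main} is exponentially small in $g$, so the corollary follows.
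\end{proof}

\end{document}
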